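\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\HS}{\mathrm{HS}}

\title{The Morse Index and the Laplace Spectrum \\ of Minimal Surfaces in the 4-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For superminimal surfaces in round spheres, Riemann--Roch produces Jacobi eigenfields of eigenvalue $-2$ in proportion to the area. For a general minimal surface of high genus and codimension at least two, no comparable supply of unstable directions has been available.

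We show that the Morse index of any closed minimal surface in $\Sph^4$ controls its entire Laplace spectrum: the eigenvalues $\mu_k$ satisfy $\sum (\mu_k+2)^{-2} \leq 1200\,\Ind$. Consequently, a minimal surface of area $A$ and genus $g$ has index at least $cA^2/(A+g)$, the index of finite covers grows linearly with the degree, and minimal surfaces of bounded index cannot equidistribute. The eigenvalues responsible can be taken below any fixed level greater than $-2$. The proof rests on a Hilbert--Schmidt estimate for the commutators of the coordinate functions with the Green operator of a Dirac operator.
\end{abstract}

\section{Introduction}

\subsection{Background: The Index of Minimal Surfaces in Spheres}

Let $u \colon \Sigma^2 \to \Sph^n$ be a minimal immersion of a closed connected surface into the unit sphere. We write $A$ for its area, $\chi$ for its Euler characteristic, and $g$ for its genus when it is orientable. The Hessian of area at $u$ is the quadratic form
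$$\mathcal{Q}(\eta) = \int_\Sigma \langle \mathcal{L}\eta, \eta\rangle$$
on normal vector fields, where $\mathcal{L}$ is the \textit{Jacobi operator}. The \textit{Morse index} $\Ind(u)$ is the number of negative eigenvalues of $\mathcal{L}$, counted with multiplicity. By a theorem of Simons \cite{Simons}, $-2$ is always an eigenvalue.

One would like to know whether a large or complicated minimal surface must have large index. In the opposite direction, Ejiri and Micallef \cite{EM} proved that $\Ind(u) \leq C_n(A+g)$. For embedded surfaces in $\Sph^3$ this estimate can be reversed: the index bounds the genus linearly by work of Savo \cite{Savo}, and the genus bounds the area linearly by work of Choi and Wang \cite{CW}. The latter is deduced from a lower bound for the first Laplace eigenvalue that is independent of the surface. Both arguments are specific to codimension one.

In higher codimension, the best results concern \textit{superminimal} surfaces. For these, Ejiri \cite{Ejiri} identified the $(-2)$-eigenspace of $\mathcal{L}$ with a space of holomorphic sections, whose dimension can be estimated by Riemann--Roch. Montiel and Urbano \cite{MU} found that superminimal surfaces in $\Sph^4$ have index $A/\pi - \chi$. Madnick \cite{Madnick} showed that for null-torsion holomorphic curves in $\Sph^6$ of genus at most six, the eigenvalue $-2$ has multiplicity exactly $A/\pi$. The present work grew out of asking how much of this relation between area and the low Jacobi spectrum survives when the holomorphic sections are gone.

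\subsection{Background: Minimal Surfaces in the $4$-Sphere}

Codimension two has recently seen rapid progress at the bottom of the index scale. Kusner and Wang \cite{KW} showed that minimal tori in $\Sph^4$ have index at least six, and Bernstein and Ketover \cite{BK} extended this to all orientable minimal surfaces other than great spheres. Carlotto, Li and Wang \cite{CLW} characterized the Veronese projective plane by its index, using a Dirac operator. In $\R^4$, Li, Wu and Zhou \cite{LWZ} proved that complete stable minimal surfaces are holomorphic, removing the parabolicity hypothesis from Micallef's theorem \cite{Micallef}. See also Li and Wang \cite{LW}.

Much less is known about how the index grows. Bernstein and Ketover \cite[Proposition 4.1]{BK} bound the number of Laplace eigenvalues \emph{below $2$} in terms of the index, and deduce \cite[Corollary 4.2]{BK} that
\begin{equation} \label{eq:BK}
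\Ind(u) \geq \frac{cA}{g+1}.
\end{equation}
Combining their proposition with Hassannezhad's inequality \cite{Has} also gives $\Ind(u) \geq cA - C(g+1)$. Neither estimate forces the index to grow once the genus is a large multiple of the area. The obstacle is that the test fields involved say nothing about Laplace eigenvalues above $2$.

\begin{rmk}
In \cite[\S1.1]{Madnick}, the estimate $\Ind(u) \geq \frac12(A/\pi - \chi)$ of Micallef and Wolfson \cite{MW} is recorded for minimal surfaces in $\Sph^4$ without further hypothesis. Its right side is the Riemann--Roch number of the normal bundle when the surface is superminimal (compare \cite[\S4.1]{KW}). We know of no proof of this estimate for general minimal surfaces.
\end{rmk}

\subsection{Main Results}

From now on, $u \colon \Sigma \to \Sph^4$ is a minimal immersion of a closed connected surface, which need not be orientable or embedded. Let
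$$0 = \mu_0 < \mu_1 \leq \mu_2 \leq \cdots$$
be the eigenvalues of $-\Delta$ on functions. For $0 < t \leq 2$, let
$$N_t(u) := \text{the number of eigenvalues of $\mathcal{L}$ less than $-2+t$,}$$
counted with multiplicity. Thus $N_2(u) = \Ind(u)$. Our main theorem bounds the whole Laplace spectrum from below, with no dependence on area or topology.

\begin{thm} \label{thm:Spectrum}
Let $u \colon \Sigma \to \Sph^4$ be a closed minimal surface. For $0 < t \leq 2$,
\begin{equation} \label{eq:Main}
\sum_{k=0}^\infty \frac{1}{(\mu_k+2)^2} \leq \frac{2400}{t}\, N_t(u).
\end{equation}
In particular, the sum is at most $1200\,\Ind(u)$, and for every $k \geq 0$,
$$\mu_k + 2 \geq \sqrt{\frac{k+1}{1200\,\Ind(u)}}.$$
\end{thm}

We have not optimized the constant. For fixed $t$, the linear dependence on $N_t(u)$ cannot be improved, since on large square covers of the Clifford torus both sides of (\ref{eq:Main}) are comparable to $A$. Note that $\sqrt{k}$ is the growth rate of the eigenvalues of a $4$-manifold. Roughly, a surface of bounded index has no more slowly varying functions than the sphere containing it, however large its area may be.

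Our second result is an estimate for the area. Put $\chi_- := \max(0,-\chi)$.

\begin{thm} \label{thm:Area}
There is a universal constant $c>0$ such that every closed minimal surface $u \colon \Sigma \to \Sph^4$ satisfies
$$N_t(u) \geq c\,t\,\frac{A^2}{A + \chi_-} \qquad \text{for } 0 < t \leq 2.$$
In particular, every connected $d$-sheeted cover of $\Sigma$ has index at least $2c\,d\,A^2/(A+\chi_-)$.
\end{thm}

When $g \geq A$, this improves (\ref{eq:BK}) by a factor of order $A$. Together with \cite{EM}, it shows that the index is comparable to the area in any family of orientable surfaces for which $g/A$ is bounded. It also shows that in a family of bounded index and unbounded area, $|\chi|$ must grow at least quadratically with the area.

The exponent in (\ref{eq:Main}) is the critical one in dimension four. This restricts where surfaces of bounded index can accumulate.

\begin{thm} \label{thm:Equi}
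Let $u_j \colon \Sigma_j \to \Sph^4$ be closed minimal surfaces whose area measures, normalized to have mass one, converge weakly to a measure $\nu$ on $\Sph^4$. If $\nu$ has a nonzero absolutely continuous part, then $N_t(u_j) \to \infty$ for each $t \in (0,2]$. In particular, minimal surfaces of bounded index cannot equidistribute in $\Sph^4$.
\end{thm}

Here is the idea behind Theorem \ref{thm:Spectrum}. A spinor field $\psi$ along $\Sigma$ and a point $y \in \Sph^4$ determine four normal fields. The sum of their second variations is an expression in $\psi$ and $D\psi$, where $D$ is a Dirac operator, weighted by the squared distance to $y$. No second fundamental form appears. When $y$ lies on the surface, the weight allows $\psi$ to have a simple pole there at no cost. We put a pole at each point of $\Sigma$ in turn and integrate over its location. The result is a Hilbert--Schmidt bound for the commutators of a Green operator of $D$ with the coordinates of $\R^5$. A Clifford trace then extracts the resolvent of the scalar Laplacian from these commutators.

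Several ingredients are not ours. Averaging the second variation over a family of fields goes back to Simons \cite{Simons} and Lawson--Simons \cite{LS}. A relation between the Dirac operator and the index form of a minimal surface in $\Sph^4$ appears in \cite[\S3]{CLW}, and we claim no priority for the version in Proposition \ref{prop:SecondVar}. Test sections with a single singular point are used in \cite{LW}. Measuring dimension by the summability of commutators is an idea of Voiculescu \cite{Voi} and Connes \cite{Connes}. Our contribution is the commutator estimate, Proposition \ref{prop:Commutator}, and its consequences.

\subsection{Open Questions}

\begin{enumerate}
\item Does every closed minimal surface in $\Sph^4$ satisfy $\Ind(u) \geq c(A+\chi_-)$? Our results fall short of this. They do not show that the index alone bounds either the area or the genus. They do show that a sequence of bounded index and unbounded area would have $\chi_-$ at least of order $A^2$, and that all of its normalized limit measures would be singular.
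\item Does Theorem \ref{thm:Spectrum} hold in $\Sph^n$ for any $n \geq 5$? Our second variation formula uses that the tangent and normal bundles both have rank two.
\end{enumerate}

\subsection{Organization}

In \S2 we record a formula for $\mathcal{Q}$ and our conventions on Hilbert--Schmidt norms. In \S3 we describe spinors along $\Sigma$ using $8 \times 8$ matrices, so no background in spin geometry is needed. In \S4 we derive the weighted second variation formula and construct the Green operator. Theorem \ref{thm:Spectrum} is proved in \S5, and Theorems \ref{thm:Area} and \ref{thm:Equi} in \S6. One algebraic calculation is postponed to the Appendix.

\section{Preliminaries}

\subsection{Minimal Surfaces in $\Sph^4$}

Let $\epsilon_1, \ldots, \epsilon_5$ be the standard basis of $\R^5$, and let $x = \sum x_a \epsilon_a \colon \Sigma \to \R^5$ be the position vector of $u$. We use local orthonormal frames $(e_1,\ldots,e_4)$ of $u^*T\Sph^4$ with $e_1,e_2$ tangent to $\Sigma$. Indices range over $1 \leq i \leq 2$, $3 \leq \alpha \leq 4$ and $1 \leq m \leq 4$. We have
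\begin{equation} \label{eq:Coordinates}
\Delta x_a = -2x_a, \qquad \sum_a \epsilon_a \otimes \nabla x_a = \sum_i e_i \otimes e_i, \qquad \sum_a |\nabla x_a|^2 = 2.
\end{equation}
Let $\overline\nabla$ be the Levi-Civita connection of $\Sph^4$ and let $\II$ be the second fundamental form of $u$. For a normal field $\eta$, let $B_\eta$ be the symmetric trace-free endomorphism of $T\Sigma$ given by $\langle B_\eta X, Y\rangle = \langle \II(X,Y),\eta\rangle$. Then
$$\mathcal{Q}(\eta) = \int_\Sigma |\nabla^\perp \eta|^2 - |B_\eta|^2 - 2|\eta|^2.$$
Our test fields will arise as normal parts of ambient fields, so the following standard form of $\mathcal{Q}$ is more convenient.

\begin{lem} \label{lem:Ambient}
Let $V \in \Gamma(u^*T\Sph^4)$ and set $V_{im} := \langle \overline\nabla_{e_i}V, e_m\rangle$. Then
$$\mathcal{Q}(V^\perp) = \int_\Sigma \sum_{i,\alpha} V_{i\alpha}^2 + 2(V_{11}V_{22} - V_{12}V_{21}) - 2|V^\perp|^2 - |V^\top|^2.$$
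\end{lem}

\begin{proof}
Write $\eta = V^\perp$ and $X = V^\top$. The normal part of $\overline\nabla V$ is $\nabla^\perp\eta + \II(\cdot,X)$, and its tangential part is $\nabla X - B_\eta$. The first two terms of the integrand therefore add up to
$$|\nabla^\perp\eta|^2 - |B_\eta|^2 + 2\Big( \sum_i\langle \nabla^\perp_{e_i}\eta, \II(e_i,X)\rangle + \langle B_\eta, \nabla X\rangle \Big) + |\II(\cdot,X)|^2 + 2\det \nabla X.$$
By the Codazzi equation and minimality, the expression in parentheses is $\mathrm{div}(B_\eta X)$. If $K$ is the Gauss curvature, the Gauss equation gives $|\II(\cdot,X)|^2 = (1-K)|X|^2$, while integration by parts gives $\int 2\det\nabla X = \int K|X|^2$. The formula follows.
\end{proof}

\subsection{Hilbert--Schmidt Norms}

All Hilbert spaces are real. If $b$ is a bounded bilinear form on $H \times H'$, we set
$$\|b\|_{\HS}^2 := \sum_{k,l} b(f_k,f'_l)^2 \in [0,\infty],$$
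where $(f_k)$ and $(f'_l)$ are any orthonormal bases. For a bounded operator $T$, we let $\|T\|_{\HS}$ be the norm of the form $\langle T\cdot,\cdot\rangle$. We will use three familiar facts. The norm does not increase when either argument is composed with a contraction. It is lower semicontinuous under strong convergence of operators. For an integral operator, it equals the $L^2$ norm of the kernel.

\section{Spinors along Minimal Surfaces in the $4$-Sphere}

\subsection{The Spinor Bundles}

Identify $\R^5 = \R \oplus \mathbb{H}$ and $\R^8 = \mathbb{H}^2$. We let $v = (v_0,q) \in \R^5$ act on $\R^8$ by the matrix
$$\gamma(v) = \begin{pmatrix} v_0 & q \\ \overline{q} & -v_0 \end{pmatrix},$$
and we abbreviate $\gamma(v)\xi$ to $v\xi$. We will only use that these endomorphisms are symmetric and satisfy
$$vv' + v'v = 2\langle v,v'\rangle.$$
For $y \in \Sph^4$, let $S_y^\pm \subset \R^8$ be the $(\pm1)$-eigenspaces of $y$. They are orthogonal and four-dimensional, and they are interchanged by each unit vector in $T_y\Sph^4$. Pulling back by $u$ gives a splitting $\Sigma \times \R^8 = S^+ \oplus S^-$, with projections
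$$\xi^\pm = \Pi^\pm \xi = \tfrac12(1 \pm x)\xi.$$
We give $S^\pm$ the metric connections $\nabla = \Pi^\pm \circ d$. These satisfy $\nabla(V\psi) = (\overline\nabla V)\psi + V\nabla\psi$ for $V \in \Gamma(u^*T\Sph^4)$. For a constant $\xi \in \R^8$,
\begin{equation} \label{eq:Killing}
\nabla_{e_i}\xi^\pm = \pm\tfrac12 e_i \xi^\mp.
\end{equation}

\subsection{The Dirac Operator}

The \textit{Dirac operator} of $u$ is the elliptic operator
$$D = e_1\nabla_{e_1} + e_2\nabla_{e_2} \colon \Gamma(S^+) \to \Gamma(S^-).$$
Because the mean curvature vanishes, its formal adjoint is $D^* = -e_1\nabla_{e_1} - e_2\nabla_{e_2}$, acting on $\Gamma(S^-)$. Replacing $\gamma$ by $-\gamma$ interchanges $S^+$ with $S^-$ and $D$ with $D^*$. This allows the following normalization.

\medskip
\noindent\textbf{Convention:} The sign of $\gamma$ is chosen so that the Fredholm index of $D$ is nonnegative.
\medskip

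Writing $\|\cdot\|$ for $L^2$ norms, we equip the Sobolev spaces $H^1(S^+)$, $H^1(S^-)$ and $H^1(\Sigma)$ with the Hilbert norms
\begin{equation} \label{eq:Norms}
\|\psi\|_1^2 = \|D\psi\|^2 + \|\psi\|^2, \qquad \|\tau\|_1^2 = \|D^*\tau\|^2 + \|\tau\|^2, \qquad \|f\|_1^2 = \|\nabla f\|^2 + 2\|f\|^2.
\end{equation}
The next lemma lets us pass between functions and spinors.

\begin{lem} \label{lem:Traces}
Let $\xi$ run over an orthonormal basis of $\R^8$.

(a) For $f \in H^1(\Sigma)$, we have $\sum_\xi \|f\xi^+\|_1^2 = \sum_\xi \|f\xi^-\|_1^2 = 4\|f\|_1^2$.

(b) At each point of $\Sigma$, we have $\sum_a \sum_\xi \langle (\nabla x_a)\xi^+, (\epsilon_a\xi)^-\rangle = 8$.
\end{lem}

\begin{proof}
(a) By (\ref{eq:Killing}), $D(f\xi^+) = (\nabla f)\xi^+ + f\xi^-$. Now $\sum_\xi|\xi^\pm|^2 = 4$, and $\sum_\xi\langle (\nabla f)\xi^+,\xi^-\rangle$ is the trace of $\Pi^-(\nabla f)\Pi^+$, which is zero. Hence $\sum_\xi |D(f\xi^+)|^2 = 4|\nabla f|^2 + 4f^2$. Adding $\sum_\xi|f\xi^+|^2 = 4f^2$ gives the claim. The calculation for $\xi^-$ is the same.

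(b) By (\ref{eq:Coordinates}), the sum equals $\sum_a \mathrm{tr}\big(\epsilon_a (\nabla x_a)\Pi^+\big) = \sum_i \mathrm{tr}(e_ie_i\Pi^+) = 8$.
\end{proof}

\section{The Second Variation of Area}

In \S4.1 we express sums of second variations through $D$. In \S4.2 we use this to invert $D$, up to an error whose rank is controlled by $N_t(u)$.

\subsection{A Weighted Second Variation Formula}

Given $\psi \in \Gamma(S^+)$ and a constant $\xi \in \R^8$, define $V(\psi,\xi) \in \Gamma(u^*T\Sph^4)$ and $\eta(\psi,\xi) \in \Gamma(N\Sigma)$ by
$$V(\psi,\xi) := \sum_m \langle e_m\psi,\xi\rangle\, e_m, \qquad \eta(\psi,\xi) := V(\psi,\xi)^\perp.$$
For $y \in \Sph^4$, let
$$w_y := 1 - \langle x,y\rangle = \tfrac12|x-y|^2.$$

\begin{prop} \label{prop:SecondVar}
Let $y \in \Sph^4$, let $\xi_1,\ldots,\xi_4$ be an orthonormal basis of $S_y^+$, and let $\psi \in H^1(S^+)$. Then
\begin{align}
\sum_{l=1}^4 |\eta(\psi,\xi_l)|^2 &= w_y|\psi|^2, \label{eq:SumNorms} \\
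\sum_{l=1}^4 \mathcal{Q}\big(\eta(\psi,\xi_l)\big) &= \int_\Sigma w_y\big(|D\psi|^2 - 2|\psi|^2\big). \label{eq:SumQ}
\end{align}
\end{prop}

To prove this, we polarize the first-order part of Lemma \ref{lem:Ambient}. For arrays $\Phi = (\Phi_{im})$ and $\Psi = (\Psi_{im})$ with entries in $\R^8$, put
$$\mathcal{E}(\Phi,\Psi) := \sum_{i,\alpha}\langle\Phi_{i\alpha},\Psi_{i\alpha}\rangle + \langle\Phi_{11},\Psi_{22}\rangle + \langle\Phi_{22},\Psi_{11}\rangle - \langle\Phi_{12},\Psi_{21}\rangle - \langle\Phi_{21},\Psi_{12}\rangle.$$
This is a symmetric bilinear form. The arrays that concern us are
$$\Phi^-_{im} := e_m\nabla_{e_i}\psi \in S^-, \qquad \Phi^+_{im} := -\tfrac12 e_ie_m\psi \in S^+.$$
The following lemma is verified in the Appendix.

\begin{lem} \label{lem:Algebra}
For $v \in T_x\Sph^4$,
$$\mathcal{E}(\Phi^-,\Phi^-) = 2|D\psi|^2, \qquad \mathcal{E}(\Phi^+,\Phi^+) = 2|\psi|^2, \qquad \mathcal{E}(v\Phi^+,\Phi^-) = -\langle v,\nabla|\psi|^2\rangle.$$
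\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:SecondVar}]
By density, we may take $\psi$ smooth. Write $y = sx + v$, where $s = \langle x,y\rangle$ and $v \in T_x\Sph^4$, so that $v^\top = \nabla s$. The orthogonal projection onto $S_y^+$ is $\frac12(1+sx+v)$. Thus, for all $\sigma,\sigma' \in \R^8$,
\begin{equation} \label{eq:Projection}
\sum_l \langle\sigma,\xi_l\rangle\langle\sigma',\xi_l\rangle = \tfrac12\big\langle (1+sx+v)\sigma,\sigma'\big\rangle.
\end{equation}
Taking $\sigma = \sigma' = e_m\psi \in S^-$ gives $\sum_l\langle e_m\psi,\xi_l\rangle^2 = \frac12(1-s)|\psi|^2$ for each $m$. This proves (\ref{eq:SumNorms}). It also shows that the last two terms in Lemma \ref{lem:Ambient}, summed over the fields $V(\psi,\xi_l)$, contribute $-3(1-s)|\psi|^2$.

Next, since $\langle e_m\psi,\xi\rangle = \langle e_m\psi,\xi^-\rangle$, equation (\ref{eq:Killing}) yields
$$V(\psi,\xi)_{im} = \langle e_m\nabla_{e_i}\psi,\xi^-\rangle - \tfrac12\langle e_m\psi,e_i\xi^+\rangle = \langle\Phi^-_{im} + \Phi^+_{im},\xi\rangle.$$
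By (\ref{eq:Projection}), the remaining terms in Lemma \ref{lem:Ambient} contribute
$$\frac{1-s}{2}\,\mathcal{E}(\Phi^-,\Phi^-) + \frac{1+s}{2}\,\mathcal{E}(\Phi^+,\Phi^+) + \mathcal{E}(v\Phi^+,\Phi^-).$$
Lemma \ref{lem:Algebra} now gives
$$\sum_l \mathcal{Q}\big(\eta(\psi,\xi_l)\big) = \int_\Sigma (1-s)|D\psi|^2 + (1+s)|\psi|^2 - \langle\nabla s,\nabla|\psi|^2\rangle - 3(1-s)|\psi|^2.$$
Finally, $-\int\langle\nabla s,\nabla|\psi|^2\rangle = \int(\Delta s)|\psi|^2 = -2\int s|\psi|^2$, and (\ref{eq:SumQ}) follows.
\end{proof}

\subsection{A Green Operator}

Fix $t \in (0,2]$ and abbreviate $N := N_t(u)$. Let $E \subset \Gamma(N\Sigma)$ be the $N$-dimensional span of the eigenfields of $\mathcal{L}$ with eigenvalue less than $-2+t$. Set
$$W := \mathrm{span}\{\eta\,\xi^- : \eta \in E,\ \xi \in \R^8\} \subset \Gamma(S^+),$$
so that $\dim W \leq 8N$. Let $W^\perp$ denote the $L^2$-orthogonal complement of $W$ in $H^1(S^+)$. It is important that $W$ does not depend on the point $y$ below.

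\begin{cor} \label{cor:Weighted}
For all $\psi \in W^\perp$ and all $y \in \Sph^4$,
\begin{equation} \label{eq:Weighted}
t\int_\Sigma |x-y|^2|\psi|^2 \leq \int_\Sigma |x-y|^2|D\psi|^2.
\end{equation}
\end{cor}

\begin{proof}
For $\eta \in E$ and $\xi \in \R^8$, we have $\langle\eta(\psi,\xi),\eta\rangle = \langle\eta\psi,\xi^-\rangle = \langle\psi,\eta\xi^-\rangle$. So each $\eta(\psi,\xi)$ is $L^2$-orthogonal to $E$, and hence $\mathcal{Q}(\eta(\psi,\xi)) \geq (t-2)\|\eta(\psi,\xi)\|^2$. Now sum over an orthonormal basis of $S_y^+$ and apply Proposition \ref{prop:SecondVar}.
\end{proof}

Adding the inequalities (\ref{eq:Weighted}) for $y$ and $-y$ shows that $D \colon W^\perp \to L^2(S^-)$ is injective. This operator is Fredholm, and by our Convention its index is at least $-8N$. Its range is therefore closed and has codimension at most $8N$.

Let $P$ be the orthogonal projection of $L^2(S^-)$ onto the orthogonal complement of this range, and define the bounded operator
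$$G := (D|_{W^\perp})^{-1}(1-P) \colon L^2(S^-) \to W^\perp.$$
Thus
\begin{equation} \label{eq:Green}
\mathrm{rank}\,P \leq 8N, \qquad DG = 1-P, \qquad GD\psi = \psi \ \text{ for } \psi \in W^\perp.
\end{equation}

\section{The Laplace Spectrum: Proof of Theorem \ref{thm:Spectrum}}

\subsection{Strategy of Proof}

Regard each coordinate $x_a$ as a multiplication operator, and consider the commutators
$$[x_a,G] = x_aG - Gx_a \colon L^2(S^-) \to L^2(S^+).$$
The central estimate of this paper is the following.

\begin{prop} \label{prop:Commutator}
We have
$$\sum_{a=1}^5 \big\|[x_a,G]\big\|_{\HS}^2 \leq \frac{16N}{t}.$$
\end{prop}

If $G$ were a true inverse of $D$, we would have $[x_a,G] = G\,(\nabla x_a)\,G$. The proposition would then bound the Hilbert--Schmidt norms of the bilinear forms
$$c_a(\psi,\tau) := \int_\Sigma \langle(\nabla x_a)\psi,\tau\rangle \quad \text{on } H^1(S^+) \times H^1(S^-),$$
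taken with respect to (\ref{eq:Norms}). The finite-rank errors turn out to be harmless:

\begin{prop} \label{prop:Forms}
We have
$$\sum_{a=1}^5\|c_a\|_{\HS}^2 \leq \frac{240N}{t}.$$
\end{prop}

These two propositions are proved in \S5.2 and \S5.3. We first deduce the theorem from them.

\begin{proof}[Proof of Theorem \ref{thm:Spectrum}]
Consider the form $b(f,h) := \int_\Sigma fh$ on $H^1(\Sigma) \times H^1(\Sigma)$. Evaluating it on a basis of Laplace eigenfunctions gives
$$\|b\|_{\HS}^2 = \sum_k (\mu_k+2)^{-2}.$$
Let $\xi$ run over an orthonormal basis of $\R^8$. By Lemma \ref{lem:Traces}(b),
$$8b = \sum_{a=1}^5 b_a, \qquad \text{where } \ b_a(f,h) := \sum_\xi c_a\big(f\xi^+,\,h(\epsilon_a\xi)^-\big).$$
For fixed $a$, the vectors $\epsilon_a\xi$ also form an orthonormal basis of $\R^8$. By Lemma \ref{lem:Traces}(a), the maps
$$f \mapsto \tfrac12\big(f\xi^+\big)_\xi \in H^1(S^+)^{\oplus 8}, \qquad h \mapsto \tfrac12\big(h(\epsilon_a\xi)^-\big)_\xi \in H^1(S^-)^{\oplus 8}$$
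are isometries. The form $\frac14 b_a$ is the pullback under these maps of the direct sum of eight copies of $c_a$. Therefore $\|b_a\|_{\HS}^2 \leq 16\cdot 8\,\|c_a\|_{\HS}^2$, and
$$\|b\|_{\HS}^2 \leq \frac{5}{64}\sum_a\|b_a\|_{\HS}^2 \leq 10\sum_a\|c_a\|_{\HS}^2 \leq \frac{2400N}{t}.$$
This is (\ref{eq:Main}). The bound for $\mu_k$ follows because each of the first $k+1$ terms of the sum is at least $(\mu_k+2)^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Commutator}}

We would like to apply (\ref{eq:Weighted}) to $\psi = G\delta_q$ and $y = x(q)$, where $\delta_q$ is a point source at $q \in \Sigma$. To justify this, we spread the source over logarithmically many scales.

Let $d(p,q)$ be the intrinsic distance on $\Sigma$. For small $\varepsilon > 0$, define
$$k_\varepsilon(p,q) := \begin{cases} \dfrac{1}{2\pi\log(1/\varepsilon)\,d(p,q)^2} & \text{if } \varepsilon^2 \leq d(p,q) \leq \varepsilon, \\[2ex] 0 & \text{otherwise,} \end{cases}$$
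and let $K_\varepsilon$ be the operator on $L^2(S^-)$ given by
$$(K_\varepsilon\tau)(p) := \int_\Sigma k_\varepsilon(p,q)\,\Pi^-_p\tau(q)\,dq.$$
The surface is fixed while $\varepsilon \to 0$, so the rates of convergence below may depend on it.

\begin{lem} \label{lem:Mollifier}
The operators $K_\varepsilon$ are self-adjoint. As $\varepsilon \to 0$, we have $K_\varepsilon \to 1$ strongly and $\sum_a\|[x_a,K_\varepsilon]\|_{\HS}^2 \to 0$.
\end{lem}

\begin{proof}
Self-adjointness follows from the symmetry of $k_\varepsilon$, since $\langle\Pi_p^-\tau(q),\tau'(p)\rangle = \langle\tau(q),\tau'(p)\rangle$. In geodesic polar coordinates we find, uniformly in $p$,
$$\int_\Sigma k_\varepsilon(p,q)\,dq = 1+o(1), \qquad \int_\Sigma d(p,q)^2k_\varepsilon(p,q)^2\,dq = \frac{1+o(1)}{2\pi\log(1/\varepsilon)}.$$
The first formula shows that $K_\varepsilon\tau \to \tau$ uniformly when $\tau$ is continuous. By Schur's test, it also shows that the $K_\varepsilon$ are uniformly bounded. Hence $K_\varepsilon \to 1$ strongly. Since $S^-$ has rank four and $|x(p)-x(q)| \leq d(p,q)$, the second formula gives
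$$\sum_a\|[x_a,K_\varepsilon]\|_{\HS}^2 \leq 4\iint |x(p)-x(q)|^2k_\varepsilon(p,q)^2\,dp\,dq \to 0. \qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Commutator}]
For $q \in \Sigma$ and $\zeta$ in the fiber of $S^-$ at $q$, let $\kappa_{q,\zeta} := k_\varepsilon(\cdot,q)\,\zeta^- \in L^2(S^-)$. If $T \colon L^2(S^-) \to L^2(S^\pm)$ is any bounded operator, then $TK_\varepsilon$ is the integral operator whose kernel at $(p,q)$ is $\zeta \mapsto (T\kappa_{q,\zeta})(p)$. Consequently,
\begin{equation} \label{eq:Kernel}
\sum_a\|[x_a,TK_\varepsilon]\|_{\HS}^2 = \int_\Sigma \sum_\zeta \left( \int_\Sigma |x(p)-x(q)|^2\,|T\kappa_{q,\zeta}|^2(p)\,dp \right) dq,
\end{equation}
where $\zeta$ runs over an orthonormal basis of the fiber at $q$.

Apply Corollary \ref{cor:Weighted} with $y = x(q)$ and $\psi = G\kappa_{q,\zeta} \in W^\perp$, noting that $D\psi = (1-P)\kappa_{q,\zeta}$. Sum over $\zeta$ and integrate in $q$. Using (\ref{eq:Kernel}) for $T = G$ and for $T = 1-P$, we obtain
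\begin{equation} \label{eq:Regularized}
t\sum_a\|[x_a,GK_\varepsilon]\|_{\HS}^2 \leq \sum_a\big\|[x_a,K_\varepsilon] - [x_a,PK_\varepsilon]\big\|_{\HS}^2.
\end{equation}

Now let $\varepsilon \to 0$. On the left, $[x_a,GK_\varepsilon] \to [x_a,G]$ strongly. On the right, $[x_a,K_\varepsilon] \to 0$ in Hilbert--Schmidt norm by Lemma \ref{lem:Mollifier}. Moreover,
$$\|PK_\varepsilon - P\|_{\HS} = \|(K_\varepsilon - 1)P\|_{\HS} \to 0,$$
because $P$ has finite rank. By lower semicontinuity, (\ref{eq:Regularized}) therefore implies
$$t\sum_a\|[x_a,G]\|_{\HS}^2 \leq \sum_a\|[x_a,P]\|_{\HS}^2.$$
Finally, since $\sum_a x_a^2 = 1$,
$$\sum_a\|[x_a,P]\|_{\HS}^2 = 2\sum_a\|(1-P)x_aP\|_{\HS}^2 \leq 2\sum_a\|x_aP\|_{\HS}^2 = 2\,\mathrm{rank}\,P \leq 16N. \qedhere$$
\end{proof}

\subsection{Proof of Proposition \ref{prop:Forms}}

Consider the closed subspaces
\begin{align*}
U &:= \{\psi \in H^1(S^+) : \psi,\ x_1\psi,\ \ldots,\ x_5\psi \in W^\perp\}, & U' &:= \{\tau \in H^1(S^-) : P\tau = 0\}.
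\end{align*}
Their codimensions are at most $48N$ and $8N$, respectively. For $\psi \in U$, the identities (\ref{eq:Green}) give
$$[x_a,G]D\psi = x_a\psi - G\big(D(x_a\psi) - (\nabla x_a)\psi\big) = G\big((\nabla x_a)\psi\big).$$
If also $\tau \in U'$, then
$$\big\langle[x_a,G]D\psi,\,D^*\tau\big\rangle_{L^2} = \big\langle(1-P)(\nabla x_a)\psi,\,\tau\big\rangle_{L^2} = c_a(\psi,\tau).$$
With the norms (\ref{eq:Norms}), both $D$ and $D^*$ are contractions from $H^1$ to $L^2$. Proposition \ref{prop:Commutator} thus yields
$$\sum_a\big\|c_a|_{U\times U'}\big\|_{\HS}^2 \leq \frac{16N}{t}.$$

Extend orthonormal bases of $U$ and $U'$ to orthonormal bases $(\psi_k)$ of $H^1(S^+)$ and $(\tau_l)$ of $H^1(S^-)$. This adds at most $56N$ vectors in total. For any fixed $k$, the sum $\sum_l c_a(\psi_k,\tau_l)^2$ is the squared norm of the functional $c_a(\psi_k,\cdot)$ on $H^1(S^-)$. So by (\ref{eq:Coordinates}),
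$$\sum_a\sum_l c_a(\psi_k,\tau_l)^2 \leq \sum_a\|(\nabla x_a)\psi_k\|^2 = 2\|\psi_k\|^2 \leq 2.$$
The same bound holds with $l$ fixed and the sum taken over $k$. As $t \leq 2$, we conclude that
$$\sum_a\|c_a\|_{\HS}^2 \leq \frac{16N}{t} + 112N \leq \frac{240N}{t}.$$
This proves Proposition \ref{prop:Forms} and completes the proof of Theorem \ref{thm:Spectrum}. \qed

\section{Area and Equidistribution: Proofs of Theorems \ref{thm:Area} and \ref{thm:Equi}}

Both theorems follow by comparing (\ref{eq:Main}) with upper bounds for the $\mu_k$. The first upper bound comes from the conformal class of $\Sigma$, and the second from the ambient sphere.

\subsection{The Area}

We use the two-dimensional case of a theorem of Hassannezhad \cite[Theorem 1.1]{Has}. It states that on a closed Riemannian surface of area $A$, the product $\mu_kA$ is at most a universal multiple of $k + \mathcal{V}$. Here $\mathcal{V}$ is the infimum of the areas of the conformal metrics with curvature at least $-1$. By uniformization, $\mathcal{V} \leq 2\pi\chi_-$. Hence there is a universal constant $C_0$ with
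$$\mu_kA \leq C_0(k+\chi_-) \qquad \text{for all } k \geq 0.$$

\begin{proof}[Proof of Theorem \ref{thm:Area}]
Put $M := A + \chi_-$. There are at least $M$ integers $k$ with $0 \leq k \leq M$, and each satisfies $\mu_k + 2 \leq (2C_0+2)M/A$. By Theorem \ref{thm:Spectrum},
$$\frac{2400}{t}\,N_t(u) \geq M\cdot\frac{A^2}{(2C_0+2)^2M^2} = \frac{1}{(2C_0+2)^2}\cdot\frac{A^2}{A+\chi_-}.$$
For the last assertion, take $t = 2$ and note that passing to a $d$-sheeted cover multiplies both $A$ and $\chi_-$ by $d$.
\end{proof}

\begin{rmk}
The Gauss equation gives $\int_\Sigma|\II|^2 = 2A - 4\pi\chi$, so $\chi_- \leq \frac{1}{4\pi}\int_\Sigma|\II|^2$. Theorem \ref{thm:Area} therefore implies
$$A \leq C\,\Ind(u)\left(1 + \frac1A\int_\Sigma|\II|^2\right)$$
with a universal constant $C$. That is, a bound on the \emph{average} curvature is enough for the index to control the area linearly.
\end{rmk}

\subsection{Limits of Area Measures}

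\begin{proof}[Proof of Theorem \ref{thm:Equi}]
Let $\nu_j$ be the normalized area measure of $u_j$, pushed forward to $\Sph^4$. Let $B_r(y)$ denote an open geodesic ball in $\Sph^4$. Since $\nu$ has a nonzero absolutely continuous part, the Lebesgue differentiation theorem shows that $r^{-4}\nu(B_r(y))$ has a finite positive limit as $r \to 0$ for all $y$ in a set of positive volume. Because $3^4 < 82$, there are $r_0 > 0$ and a set $Z \subset \Sph^4$ of positive volume such that
$$0 < \nu(B_{3r}(y)) < 82\,\nu(B_r(y)) \qquad \text{for all } y \in Z \text{ and } 0 < r < r_0.$$

Fix $r < r_0$ and choose a maximal $5r$-separated subset $Y \subset Z$. The balls of radius $5r$ about its points cover $Z$. So $Y$ has at least $c_1r^{-4}$ points, with $c_1 > 0$ independent of $r$.

For $y \in Y$, let $f_y$ be a $\frac1r$-Lipschitz function on $\Sph^4$ that equals $1$ on $B_r(y)$ and vanishes outside $B_{2r}(y)$. The functions $f_y \circ u_j$ have disjoint supports. By weak convergence they are nonzero for large $j$, and
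$$\limsup_{j\to\infty}\frac{\int_{\Sigma_j}|\nabla(f_y\circ u_j)|^2}{\int_{\Sigma_j}(f_y\circ u_j)^2} \leq \limsup_{j\to\infty}\frac{\nu_j(\overline{B_{2r}(y)})}{r^2\,\nu_j(B_r(y))} \leq \frac{82}{r^2}.$$
By the min-max principle, $\limsup_j\mu_k(\Sigma_j) \leq 82r^{-2}$ whenever $k+1 \leq c_1r^{-4}$. For each sufficiently large $k$ we may choose $r < r_0$ so that equality holds in the last condition. Thus there are constants $k_0$ and $C_1$ with
$$\limsup_{j\to\infty}\big(\mu_k(\Sigma_j)+2\big)^2 \leq C_1k \qquad \text{for all } k \geq k_0.$$
Theorem \ref{thm:Spectrum} and Fatou's lemma now give
$$\liminf_{j\to\infty}\frac{2400}{t}\,N_t(u_j) \geq \sum_{k\geq k_0}\frac{1}{C_1k} = \infty. \qedhere$$
\end{proof}

\section{Appendix: Proof of Lemma \ref{lem:Algebra}}

Write $\psi_i := \nabla_{e_i}\psi$. Recall that the $e_m$ act as symmetric, mutually anticommuting involutions.

For the first identity, observe that $\langle e_2\psi_1,e_1\psi_2\rangle = -\langle e_1\psi_1,e_2\psi_2\rangle$. Since there are two normal directions,
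$$\mathcal{E}(\Phi^-,\Phi^-) = 2|\psi_1|^2 + 2|\psi_2|^2 + 4\langle e_1\psi_1,e_2\psi_2\rangle = 2|D\psi|^2.$$

For the second, each $\Phi^+_{im}$ has length $\frac12|\psi|$, while $\Phi^+_{11} = \Phi^+_{22}$ and $\Phi^+_{12} = -\Phi^+_{21}$. Hence
$$\mathcal{E}(\Phi^+,\Phi^+) = \tfrac14(4+2+2)|\psi|^2 = 2|\psi|^2.$$

For the third, put $v_m := \langle v,e_m\rangle$. The terms of $\mathcal{E}(v\Phi^+,\Phi^-)$ that contain $\psi_1$ are
$$\sum_\alpha\langle v\Phi^+_{1\alpha},e_\alpha\psi_1\rangle + \langle v\Phi^+_{22},e_1\psi_1\rangle - \langle v\Phi^+_{21},e_2\psi_1\rangle = -\frac12\Big\langle\Big(e_1v - \sum_{m=2}^4 e_mve_me_1\Big)\psi,\ \psi_1\Big\rangle.$$
From $e_mve_m = 2v_me_m - v$ we get
$$\sum_{m=2}^4 e_mve_m = 2(v - v_1e_1) - 3v = -v - 2v_1e_1.$$
The operator in parentheses is therefore $e_1v + ve_1 + 2v_1 = 4v_1$, and these terms add up to $-2v_1\langle\psi,\psi_1\rangle$. Interchanging the indices $1$ and $2$ accounts for the remaining terms. Altogether,
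$$\mathcal{E}(v\Phi^+,\Phi^-) = -2\sum_i v_i\langle\psi,\psi_i\rangle = -\langle v,\nabla|\psi|^2\rangle. \qed$$

\end{document}
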